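\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Stable Singularities with Bounded $H$]{Stable Singularities with Bounded Mean Curvature for Mean Curvature Flow with Fixed Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a mean curvature flow singularity with bounded mean curvature can survive all small perturbations of the initial data. In every dimension $n\ge2$, any compact two-sided immersed hypersurface with boundary can be modified near one boundary point so that the following holds: every nearby hypersurface, evolved with its boundary fixed, becomes singular in finite time while its mean curvature stays bounded. No symmetry is assumed, and the boundary may be perturbed as well. In particular, this happens for an open set of immersed discs in $\R^3$ spanning a round circle. For surfaces, the singularity is modeled on half of Enneper's surface.
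\end{abstract}

\maketitle

\section{Introduction}

A family of immersed hypersurfaces $F_t:M^n\to\R^{n+1}$ with unit normal $\nu$ moves by mean curvature if $(\partial_tF_t)^\perp=\mathbf H=H\nu$. When $M$ is compact, the flow can break down at a finite time $T$ only if the second fundamental form $A$ satisfies
\[
\limsup_{t\to T}\ \sup_M|A|=\infty .
\]
The extension problem asks whether the speed $H$ must then blow up too. Le--\v Se\v sum \cite{LS10} showed that it does at Type I singularities of closed hypersurfaces, and Li--Wang \cite{LW19} showed that it always does for closed embedded surfaces in $\R^3$. See Guo \cite{Guo18} for a free boundary version.

In general the answer is no. Stolarski \cite{Sto23} proved that some of the hypersurface flows of Vel\'azquez \cite{Vel94}, which have dimension at least seven, become singular with bounded mean curvature. Stolarski--Su \cite{SS26b} recently proved the same for some of the Lagrangian neck pinches they had constructed in dimensions $n\ge3$ \cite{SS26a}.

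These finite-time examples are highly symmetric, and they are selected by shooting arguments that tune away unstable modes. None of them is known to persist under perturbation. In fact, the mean curvature blows up for the slowest Vel\'azquez solutions studied by Guo--\v Se\v sum \cite{GS18}. By Lotay--Oliveira \cite{LO26}, it also blows up at the nondegenerate Lagrangian neck pinches whose stability was proved by Sz\'ekelyhidi \cite{Sze26}. One might therefore expect that a bound on $H$ prevents singularities for generic initial data.

We show that this fails, in every dimension $n\ge2$, for mean curvature flow with fixed boundary, which is the gradient flow for Plateau's problem. The boundary regularity theory of this flow was developed by White \cite{Whi21a}. He also found an open set of embedded M\"obius strips that develop boundary singularities \cite{Whi21b}. Those are modeled on smooth non-flat shrinkers, so their mean curvature is unbounded.

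\subsection{Main Result}

Let $M^n$ be a compact connected manifold with $\partial M\neq\emptyset$, and let $\overline N^{n+1}$ be a Riemannian manifold, for example $\R^{n+1}$. The \emph{flow of} a smooth two-sided immersion $F_0:M\to\overline N$ is the maximal solution $\{F_t\}_{t\in[0,T)}$ of
\begin{equation}\label{eq:flow}
(\partial_tF_t)^\perp=\mathbf H\ \text{ on }M,\qquad F_t=F_0\ \text{ on }\partial M .
\end{equation}

\begin{theorem}\label{thm:main}
Let $n\ge2$, and let $F:M^n\to\overline N^{n+1}$ be a two-sided immersion. There are an immersion $F_*$ with $F_*=F$ on $\partial M$ and an open neighborhood $\mathcal U$ of $F_*$ in $C^\infty(M,\overline N)$ such that the flow of every $F_0\in\mathcal U$ has the following properties.
\begin{enumerate}
\item The maximal time $T$ is finite.
\item The mean curvature stays bounded: $\sup_{M\times[T/2,T)}|H|<\infty$.
\item $\int_{T/2}^T\sup_M|A|\,dt=\infty$. In particular, the singularity is of Type II.
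\end{enumerate}
One can take $F_*$ regularly homotopic to $F$, arbitrarily $C^0$-close to $F$, and equal to $F$ outside any given neighborhood of any given point of $\partial M$.
\end{theorem}

The elements of $\mathcal U$ need not have the same boundary as $F$. Taking $F$ to be a flat disc in $\R^3$ gives the discs mentioned in the abstract. To our knowledge, Theorem \ref{thm:main} gives the first mean curvature flow singularities with bounded mean curvature that occur for an open set of initial data. For surfaces we identify the singularity model.

\begin{theorem}\label{thm:enneper}
Let $n=2$ and $F_0\in\mathcal U$. Suppose that $t_j\to T$ and
\begin{equation}\label{eq:points}
Q_j:=|A|(p_j,t_j)=\max_{M\times[T/2,t_j]}|A| .
\end{equation}
Then the immersions $F_{t_j}$, based at $p_j$ and dilated by $Q_j$, subconverge smoothly to one of the halves into which Enneper's surface is cut by a straight line contained in it.
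\end{theorem}

This half-surface is area-minimizing by White \cite{Whi96}. Reflection across the boundary gives closed examples, which are stable subject to one involution.

\begin{corollary}\label{cor:closed}
Let $n\ge2$, let $R$ be a reflection of $S^n$, and let $R'$ be the rotation of the round sphere $S^{n+1}$ by $\pi$ about a great $(n-1)$-sphere. Among the immersions $F_0:S^n\to S^{n+1}$ with $F_0\circ R=R'\circ F_0$, there is a nonempty open set whose flows become singular in finite time with bounded mean curvature.
\end{corollary}

The idea of the proof is easiest to see when the boundary contains a segment of the $z$-axis in $\R^3$. Consider a surface that winds around the axis like a spiral staircase, so that it is a multivalued graph $z=U(r,\alpha)$ in cylindrical coordinates. Both $H$ and $\ip{\nu}{\partial_z}$ solve the linearized flow and vanish on the axis, and $\ip{\nu}{\partial_z}$ is positive elsewhere. Hence $|H|\le\Lambda\ip{\nu}{\partial_z}$. This is the classical speed bound for graphical flows (see \cite{EH89,Hui89}). Here it yields no curvature bound, because $\ip{\nu}{\partial_z}$ vanishes on the boundary. We force a singularity by making the staircase rise near the axis and descend farther out. An elliptic precursor is Lancaster's study \cite{Lan88} of non-monotone radial limits of minimal graphs at a reentrant corner.

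Section \ref{sec:est} proves the speed bound for curved boundaries, where there is no Killing field. The substitute is a concave first integral of the geodesic flow of the boundary. Section \ref{sec:app} constructs the initial data and proves the results above.

Our hypersurfaces are not embedded, and the boundary (or the involution) is essential to the proof. We do not decide whether stable singularities with bounded mean curvature exist for closed submanifolds without symmetry, or for Lagrangians.

\section{Estimates Near the Boundary}\label{sec:est}

We use two standard facts. Both follow by writing \eqref{eq:flow} as a scalar quasilinear Dirichlet problem \cite{Lie96}.
\begin{itemize}
\item The flow of a smooth immersion exists for a short time and is unique up to reparametrization. It is smooth up to the boundary for $t>0$, it is continuous in $C^1$ at $t=0$, and $|A|=O(t^{-1/4})$ as $t\to0$.
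\item A bound on $|A|$ gives bounds on all derivatives of $A$, up to the boundary, at slightly later times. Thus $|A|$ is unbounded as $t\to T$ if $T<\infty$, and blow-ups at points satisfying \eqref{eq:points} subconverge smoothly.
\end{itemize}
We write $\Box=\partial_t-\Delta$, where $\partial_t$ is the normal time derivative, and
\[
P=\Box-|A|^2-\operatorname{Ric}(\nu,\nu).
\]
For $t>0$ we have $PH=0$ on $M$ and $H=0$ on $\partial M$.

\subsection{The Setting}

Extend the given immersion $F$ to a manifold $M'$ obtained by attaching a thin open collar to $M$. For small $a$, the normal exponential map $\Phi$ from $N:=M'\times(-a,a)$ to $\overline N$ is a local diffeomorphism, and we may assume that it remains one on a neighborhood of the closure of $N$. Put $g_0=\Phi^*g_{\overline N}$. Then $M$ and $\Gamma:=\partial M$ are embedded in $N$.

Define $\xi=\xi_1+i\xi_2:N\to\C$ as follows. The function $\xi_2$ is the second coordinate. The function $\xi_1$ is smooth on $M'$, positive in the interior of $M$, and equal to the signed distance from $\Gamma$ near $\Gamma$ and on the collar. Put $r=|\xi|$, so that $\Gamma=\{r=0\}$. Near $\Gamma$, let $y$ be the projection to $M'$ followed by the nearest point projection to $\Gamma$. The metric $g=g_0$ satisfies
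\begin{equation}\label{eq:split}
g=g_\Gamma+|d\xi|^2\quad\text{at the points of }\Gamma,
\end{equation}
where $g_\Gamma$ is the induced metric.

Now multiply all lengths, and $\xi$, by a large constant. This changes the flows only by rescaling time. We may then assume that $(y,\xi)$ identifies $\{r<5\}$ with $\Gamma\times\{|\xi|<5\}$. We may also assume that $\Gamma$ has a chart
\[
y=(z,s)\in B_{21}\subset\R\times\R^{n-2},
\]
centered at the given boundary point, in which $g_\Gamma$ is as close to Euclidean in $C^{10}$ as we wish. If $n=2$, the variable $s$ is absent. Vector fields on $\Gamma$ are extended to $\{r<5\}$ independently of $\xi$. For a vector $\nu$ at $(y,\xi)$, define $\nu^\Gamma\in T_y\Gamma$ by
\[
g_\Gamma(\nu^\Gamma,Z)=g(\nu,Z)\quad\text{for all }Z\in T_y\Gamma .
\]

Fix the following background data.
\begin{itemize}
\item A smooth function $\omega:\Gamma\to\R$, supported in $B_{15}$, with $\omega=z$ on $B_{14}$.
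\item A smooth function $\vartheta:N\to[0,1]$ that vanishes on $\{|y|\le12,\ r\le2\}$ and equals $1$ outside a compact subset of $\{|y|<14,\ r<3\}$.
\item A smooth vector field $Y$ on $N$ that equals the normal vector $-ie^{i\omega}$ along $\Gamma$.
\item A compact neighborhood $N_0$ of $M\cup\{r\le4\}$ in $N$.
\end{itemize}
Set $X_0=(1-\vartheta^2)\partial_z+\vartheta^2Y$ and $K=\{|z|\le\frac{11}2,\ |s|\le\frac{11}2\}\subset B_{12}$. For $y\in\Gamma$ put
\[
J(y)=\begin{cases}[-6,6],& y\in K,\\ [\omega(y)-\frac12,\ \omega(y)+\frac12],& y\notin K.\end{cases}
\]
The set-valued map $J$ has closed graph.

\begin{assumption}\label{ass}
The metric $g$ lies in a fixed small $C^{10}$-neighborhood of $g_0$ and satisfies \eqref{eq:split}. The two-sided immersion $F_0:M\to N_0$ is the identity on $\partial M$ and maps the interior of $M$ into $N\setminus\Gamma$. There is a continuous function $\alpha:M\to\R$ with $\xi\circ F_0=re^{i\alpha}$, and $\nu=-ie^{i\alpha}$ on $\partial M$. For a small constant $c_0>0$, the following hold along $F_0$.
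\begin{enumerate}
\item If $y_0\in\Gamma$, $r\le2$ and $d_\Gamma(y,y_0)\le2c_0$, then $[\alpha-\frac25,\alpha+\frac25]\subset J(y_0)$.
\item $\ip{\nu}{\partial_z}-\frac1{50}|\nu^\Gamma|\ge c_0r$ wherever $\vartheta<1$.
\item $\ip{\nu}{Y}\ge\frac12$ wherever $\vartheta>0$.
\end{enumerate}
\end{assumption}

Constants $c,C,t_1$ below are positive and depend only on the background data and $c_0$. It is essential that they do not depend on the curvature of $F_0$.

\begin{theorem}\label{thm:est}
There is $t_1>0$ with the following property. Let $F_0$ satisfy Assumption \ref{ass}, let $\{F_t\}_{t\in[0,T)}$ be its flow in $(N,g)$, and put $T_1=\min\{T,t_1\}$. Then on $[0,T_1)$:
\begin{enumerate}
\item the flow stays in a fixed compact subset of $N$, and interior points avoid $\Gamma$;
\item the continuous extension of $\alpha$ to $M\times[0,T_1)$ with $\xi\circ F_t=re^{i\alpha}$ satisfies $\alpha\in J(y)$ wherever $r\le1$;
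\item $\ip{\nu}{X_0}\ge c\,(r+\vartheta)^2$;
\item $H$ is bounded on $M\times[t_0,T_1)$ for every $t_0>0$.
\end{enumerate}
\end{theorem}

We decrease $t_1$ finitely many times in the course of the proof. Take a smooth function $\psi$ on $N$ that vanishes on $N_0$ and equals $1$ outside a compact set. Along the flow,
\[
\Box\psi=-\operatorname{tr}_{TM}\nabla^2\psi\le C,
\]
so $\psi\le Ct$. Hence the flow stays in the compact set $\{\psi\le\frac12\}$ if $t_1$ is small.

Let $T'\le T_1$ be maximal such that interior points avoid $\Gamma$ on $[0,T')$. Since $F_t$ is an immersion, the inward derivative of $\xi\circ F_t$ does not vanish on $\partial M$. Therefore avoiding $\Gamma$ is a $C^1$-open condition and $T'>0$. For the same reason, $\alpha$ extends continuously to $M\times[0,T')$. On $\partial M$ the inward conormal is $e^{i\alpha}$, and $\nu=-ie^{i\alpha}$. We work on $[0,T')$ and show at the end that $T'=T_1$.

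\subsection{Control of the Angle}

Let $f$ be a smooth function of $\xi$, possibly defined only locally, with Euclidean derivatives $Df$ and $D^2f$. Then $\nabla^2f=f_{ab}\,d\xi_a\,d\xi_b+f_a\nabla^2\xi_a$. By \eqref{eq:split}, there is $r_0>0$ such that $|d\xi|^2$ has trace at least $\frac34$ on every tangent hyperplane where $r\le r_0$. Hence, if $D^2f\ge m\operatorname{Id}$ with $m\ge0$, then
\begin{equation}\label{eq:convex}
\Box f\le C|Df|\ \text{ everywhere},\qquad \Box f\le-\tfrac34m+C|Df|\ \text{ where }r\le r_0 .
\end{equation}
After decreasing $r_0$, this gives
\begin{equation}\label{eq:r2}
\Box r^2\le-1\quad\text{where }r\le r_0 .
\end{equation}
We will use \eqref{eq:r2} to build quadratic barriers in the manner of Hildebrandt \cite{Hil72}.

The pair $(F_t,\alpha)$ lifts the interior of $M$ to the infinite cyclic cover $\widetilde N$ of $N\setminus\Gamma$ on which $\arg\xi$ is single-valued.

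\begin{lemma}\label{lem:speed}
For every $\delta>0$ there is $\tau(\delta)>0$, independent of $F_0$ and $g$, with the following property. If $t\le\tau(\delta)$, $t<T'$ and $r(p,t)\ge\delta$, then the lift of $F_t(p)$ lies within distance $\delta$ in $\widetilde N$ of the lifted initial hypersurface.
\end{lemma}

\begin{proof}
Suppose that the lift of $F_t(p)$ is farther away. Take a bump function $\psi$ on $\widetilde N$ that equals $1$ at this point, is supported in the $\delta$-ball about it and in $\{r>\delta/2\}$, and satisfies $|\nabla^2\psi|\le C(\delta)$. Along the lifted flow, $\psi$ vanishes initially and near $\partial M$, and $\Box\psi\le C(\delta)$. Hence $1\le C(\delta)t$.
\end{proof}

\begin{lemma}\label{lem:angle}
If $t_1$ is small, then on $[0,T')$ we have $\alpha\in J(y)$ wherever $r\le1$.
\end{lemma}

\begin{proof}
We prove the upper bound; the lower bound is symmetric. Fix $y_0\in\Gamma$, let $b=\max J(y_0)$, and set
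\[
\Omega=\{(p,t):\ d_\Gamma(y,y_0)\le c_0,\ r\le1,\ \alpha\ge b-\tfrac15\}.
\]
By Assumption \ref{ass}(1), the initial hypersurface has no points in the larger region where $d_\Gamma(y,y_0)\le2c_0$, $r\le2$ and $\alpha>b-\frac25$. Given $\delta>0$, Lemma \ref{lem:speed}, applied with a small multiple of $\delta$, therefore shows that $r<\delta$ on $\Omega$ once $t_1$ is small.

Let $k$ be obtained by mollifying $\alpha\mapsto\sin\min\{\alpha-b,\frac\pi2\}$ with a narrow even kernel. Then $|k|,|k'|\le1$ and $k+k''\ge0$. Also $k<0$ on $[b-\frac15,b)$ and $k\ge0$ on $[b,\infty)$. The Euclidean Hessian of $rk(\alpha)$ is $(k+k'')\,r\,d\alpha^2\ge0$. Put
\[
\Psi=rk(\alpha)+Lr^2-c_0^{-2}d_\Gamma(y,y_0)^2 .
\]
By \eqref{eq:convex} and \eqref{eq:r2}, we can fix $L$ so that $\Box\Psi\le C-L<0$ where $0<r\le r_0$. Next fix $\delta<\min\{r_0,1\}$ with $L\delta<-k(b-\frac15)$ and $\delta+L\delta^2<1$. These choices are uniform in $y_0$.

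On $\Omega$ we now have $\Psi\le0$ wherever $\alpha=b-\frac15$, or $d_\Gamma(y,y_0)=c_0$, or $r=0$. The set $\Omega$ is empty at $t=0$. The maximum principle gives $\Psi\le0$ on $\Omega$. Hence $\alpha<b$ at all points with $y=y_0$ and $0<r\le1$. The case $r=0$ follows because $J$ has closed graph.
\end{proof}

\subsection{The Mean Curvature Bound}

For a vector field $X$ on $N$, differentiating $\ip{\nu}{X}$ along the flow and using
\[
\nabla_t\nu=-\nabla H,\qquad \nabla_{e_i}\nu=-A_{ij}e_j,\qquad \Delta\nu=-\nabla H-|A|^2\nu+O(1)
\]
gives
\begin{equation}\label{eq:PX}
P\ip{\nu}{X}=A^{ij}(\mathcal L_Xg)_{ij}+O\big(|X|+|\nabla X|+|\nabla^2X|\big).
\end{equation}
We want the first term to be small near $\Gamma$. When $n\ge3$, however, $\Gamma$ typically has no Killing fields. We use instead the lower envelope of a family of fields, each of which is Killing at the point where it is used.

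\begin{lemma}\label{lem:G}
There is a continuous function $G(y,v)$ on $T\Gamma|_{B_{14}}$ such that
\begin{equation}\label{eq:G}
\ip{v}{\partial_z}-\tfrac1{50}|v|\le G(y,v)\le\ip{v}{\partial_z},
\end{equation}
and such that for every $(y_0,v_0)$ there is a smooth vector field $Z$ on $\Gamma$ near $y_0$ with the following properties.
\begin{enumerate}
\item $G(y,v)\le\ip{v}{Z(y)}$ for all $v$ and all $y$ near $y_0$, with equality at $(y_0,v_0)$.
\item At $y_0$ we have $\mathcal L_Zg_\Gamma=0$ and $|Z|+|\nabla Z|+|\nabla^2Z|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $v\ne0$, let $\gamma:[l_-,l_+]\to\overline B_{20}$ be the maximal unit speed geodesic of $g_\Gamma$ through $y$ in the direction $v$. Define
\[
G(y,v)=|v|\left(\frac{z(\gamma(l_+))-z(\gamma(l_-))}{l_+-l_-}-\frac1{100}\right),\qquad G(y,0)=0 .
\]
This function is positively homogeneous of degree one in $v$, and it is constant along the geodesic flow. For the Euclidean metric it equals $\ip{v}{\partial_z}-\frac1{100}|v|$. Euclidean chords through $\overline B_{14}$ meet $\partial B_{20}$ transversally, and $g_\Gamma$ is nearly Euclidean. So $G$ is smooth for $v\neq0$, and it is $C^3$-close to this model on unit vectors. It follows that \eqref{eq:G} holds, that $G$ is concave in $v$, and that for unit $v$ the Hessian $G_{vv}$ is uniformly negative definite on $v^\perp$.

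Let $e_0$ be the direction of $v_0$, or any unit vector if $v_0=0$. For a unit vector field $e$ with $e(y_0)=e_0$, put $Z(y)=G_v(y,e(y))$. Concavity and homogeneity give (1). At $y_0$,
\[
\nabla_uZ=Eu+G_{vv}\nabla_ue,
\]
where $Eu$ is the horizontal derivative of $G_v$ in the direction $u$. By Euler's identity, $\ip{Eu}{e_0}$ is the horizontal derivative of $G$ in the direction $u$. This vanishes for $u=e_0$, because $G$ is a first integral. Thus $a:=E^*e_0$ is orthogonal to $e_0$.

The map $Su=\ip{a}{u}e_0-\ip{e_0}{u}a$ is skew-symmetric, and $S-E$ takes values in $e_0^\perp$. Choose $e$, with uniformly bounded $2$-jet at $y_0$, so that $\nabla e=G_{vv}^{-1}(S-E)$ at $y_0$. Then $\nabla Z=S$ at $y_0$, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:est}]
\emph{Step 1: a bounded supersolution.} Along the flow define
\[
w=(1-\vartheta^2)\,G(y,\nu^\Gamma)+\vartheta^2\ip{\nu}{Y},
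\]
where the first term is zero if $\vartheta=1$. By \eqref{eq:G}, $w\le\ip{\nu}{X_0}\le C$.

Fix an interior point $(p,t)$ with $t>0$. Let $Z$ be given by Lemma \ref{lem:G} for the value of $(y,\nu^\Gamma)$ at this point, and put $X=(1-\vartheta^2)Z+\vartheta^2Y$. Off the support of $1-\vartheta^2$ simply put $X=Y$. Then $\ip{\nu}{X}\ge w$ near $(p,t)$, with equality at $(p,t)$. By \eqref{eq:split}, $\mathcal L_Zg$ vanishes at $(y,0)$, so it is $O(r)$ at $(y,\xi)$. Hence $|\mathcal L_Xg|\le C(r+\vartheta)$ at $F_t(p)$, and \eqref{eq:PX} gives
\begin{equation}\label{eq:Pw}
Pw\ge-C(r+\vartheta)|A|-C .
\end{equation}
This and the later inequalities for $w$ hold in the barrier sense: at each interior point, they hold for a smooth function touching $w$ from above.

By Assumption \ref{ass}(2) and (3), there is $c_1\in(0,\frac12)$ with $w\ge c_1(r+\vartheta^2)$ at $t=0$. For constants $\sigma\in(0,\min\{r_0,1\})$ and $L>0$, put
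\[
q=c_1\big(\vartheta^2+\sqrt{\sigma^2+r^2}-\sigma\big),\qquad W=w-e^{-Lt}q .
\]
Since $r$ is bounded, we have $c(r+\vartheta)^2\le q\le c_1(r+\vartheta^2)$ with $c$ independent of $\sigma$. Thus the term $e^{-Lt}q|A|^2$ in $PW$ absorbs the first term of \eqref{eq:Pw}, up to a constant. As long as $Lt\le\log2$, we obtain
\[
PW\ge e^{-Lt}\,(Lq-\Box q-C),
\]
with $C$ independent of $\sigma$ and $L$.

The function $\sqrt{\sigma^2+r^2}$ of $\xi$ is convex and $1$-Lipschitz, and its Hessian is at least $\frac1{3\sigma}\operatorname{Id}$ for $r\le\sigma$. By \eqref{eq:convex}, $-\Box q\ge-C$ everywhere, and $-\Box q\ge c/\sigma-C$ where $r\le\sigma$. Fix $\sigma$ so small that $PW>0$ where $r\le\sigma$. Then fix $L$ so large that $PW>0$ where $r\ge\sigma$. Finally, require $Lt_1\le\log2$.

Initially $W\ge0$. On $\partial M$ we have $\nu^\Gamma=0$, and $\vartheta$ vanishes on $K$. So Lemma \ref{lem:angle} gives
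\begin{equation}\label{eq:bdry}
W\ge\vartheta^2\big(\cos(\alpha-\omega)-c_1\big)\ge\vartheta^2\big(\cos\tfrac12-\tfrac12\big)\ge0\quad\text{on }\partial M .
\end{equation}
The function $m(t)=\int_0^t\max_M(|A|^2+|\operatorname{Ric}|)$ is finite on $[0,T')$. The inequality $PW>0$ prevents $e^{-m}W$ from having a negative interior minimum. Hence $W\ge0$, and (3) holds on $[0,T')$.

\emph{Step 2: the bound on $H$.} Let $t_0\in(0,T')$. By \eqref{eq:bdry}, $W(\cdot,t_0/2)$ is positive somewhere. Choose a nonzero smooth function $v_0$, compactly supported in the interior of $M$, with $0\le v_0\le W(\cdot,t_0/2)$. On $M\times[t_0/2,T)$ solve the linear problem
\[
Pv=0,\qquad v|_{\partial M}=0,\qquad v(\cdot,t_0/2)=v_0 .
\]
The maximum principle gives $v\le W\le w\le C$ for $t<T'$. For $t_0/2<t<T$, the strong maximum principle and Hopf's lemma show that $v$ is positive in the interior and has positive inward derivative on $\partial M$. Since $H$ vanishes on $\partial M$, there is $\Lambda<\infty$ with $|H|\le\Lambda v$ at time $t_0$. As $P(\Lambda v\pm H)=0$, we conclude that
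\[
|H|\le\Lambda v\le C\Lambda\quad\text{on }M\times[t_0,T').
\]

\emph{Step 3: $T'=T_1$.} Otherwise the flow is smooth at time $T'$, and $F_{T'}(p)=y_0\in\Gamma$ for some interior point $p$.

If $y_0\in K$, then $\ip{\nu}{\partial_z}\ge w\ge v>0$ at $(p,T')$. So $F_{T'}$ meets $\Gamma$ transversally at $p$. Interior intersections then exist at slightly earlier times, contrary to the definition of $T'$.

If $y_0\notin K$, then Lemma \ref{lem:angle} and continuity show that $\xi\circ F_{T'}$ maps a neighborhood of $p$ into a closed sector of angle less than $\pi$ with vertex $0$. It maps $p$ to the vertex, so $d(\xi\circ F_{T'})=0$ at $p$. This is impossible, because $F_{T'}$ is an immersion and $\ker d\xi$ has dimension $n-1$.
\end{proof}

\section{Applications}\label{sec:app}

We now construct initial data that satisfy Assumption \ref{ass} with a fixed constant $c_0$, but become singular in an arbitrarily short time.

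\subsection{The Initial Data}

Use coordinates $(y,\rho)$, with $\rho=\xi_1$, on the collar of $\partial M$ in $M$. Let $\chi$ be a cutoff function with $\chi=1$ on $[0,3]$ and $\chi=0$ on $[4,\infty)$. First replace the inclusion $M\subset N$ by the embedding
\[
\iota(y,\rho)=\big(y,\ \rho\,e^{i\omega(y)\chi(\rho)}\big).
\]
In the region $\{|y|<14,\ r<3\}$ its image is the half-helicoid $z=\alpha$. Orient it so that $\nu=-ie^{i\omega}$ on $\partial M$, and take the background field $Y$ to be an extension of its unit normal.

Next choose smooth functions $\beta$, $\kappa$ and, for $0<\eps<\frac14$, $\chi_\eps$ as follows.
\begin{itemize}
\item $\beta$ is supported in $(-5,5)$, satisfies $|\zeta+\beta(\zeta)|\le5$ there, and
\[
\zeta+\beta(\zeta)=-3\ \text{ on }[\tfrac12,\tfrac92],\qquad \zeta+\beta(\zeta)=3\ \text{ on }[-\tfrac92,-\tfrac12].
\]
\item $\kappa(s)\in[0,1]$ equals $1$ for $|s|\le3$, is supported in $\{|s|<5\}$, and satisfies $|D\kappa|\le1$. If $n=2$, put $\kappa=1$.
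\item $\chi_\eps(\rho)\in[0,1]$ equals $1$ on $[\eps,\frac12]$, is supported in $(\frac\eps2,1)$, and satisfies $|\rho\chi_\eps'|\le C$ uniformly in $\eps$.
\end{itemize}
For $(\zeta,s)\in B_{14}$ and $\rho<3$ define
\[
\iota_\eps(\zeta,s,\rho)=\big(\zeta+\chi_\eps(\rho)\kappa(s)\beta(\zeta),\ s,\ \rho e^{i\zeta}\big),
\]
and put $\iota_\eps=\iota$ elsewhere. This is an immersion, since it agrees with $\iota$ near $\rho=0$, while for $\rho>0$ the functions $(s,\xi)$ are local coordinates on it. Scaling $\beta$, and then $\omega$, down to zero gives a regular homotopy to the inclusion.

In the region $\{|y|<14,\ r<3\}$, the immersion $\iota_\eps$ is the multivalued graph
\begin{equation}\label{eq:graph}
z=U(r,\alpha,s):=\alpha+\chi_\eps(r)\kappa(s)\beta(\alpha).
\end{equation}
The height increases with $\alpha$ next to the boundary. For $\eps\le r\le\frac12$ and $|s|\le3$, however, there is a step at height $3$ followed by a step at height $-3$. Each step subtends an angle greater than $\pi$.

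We call $(F_0,g)$ a \emph{small perturbation} of $(\iota_\eps,g_0)$ if it is sufficiently $C^\infty$-close to this pair, depending on $\eps$, if $F_0$ is the identity on $\partial M$, and if $g$ satisfies \eqref{eq:split}.

\begin{proposition}\label{prop:ass}
There is $c_0>0$, independent of $\eps$, such that all small perturbations of $(\iota_\eps,g_0)$ satisfy Assumption \ref{ass}.
\end{proposition}

\begin{proof}
Consider first $(\iota_\eps,g_0)$ itself. The points where $\iota_\eps\ne\iota$ satisfy $|z|,|s|,|\alpha|\le5$ and $r\le1$. All other points with $r\le3$ satisfy $\alpha=\omega(y)$. This gives (1) with room to spare if $c_0$ is small. It also gives $\ip{\nu}{Y}=1$ near the closure of $\{\vartheta>0\}$.

On the graph \eqref{eq:graph}, the normal $\nu$ is dual to $\lambda\,(dz-dU)$, where $\lambda=|dz-dU|^{-1}$. We have $|U_r|\le C/r$, $|U_\alpha|\le C$ and $|U_s|\le10$. Hence $\lambda\ge cr$ uniformly in $\eps$. Moreover $\ip{\nu}{\partial_z}=\lambda$ and $|\nu^\Gamma|\le25\lambda$. So the left side of (2) is at least $\lambda/2\ge2c_0r$ if $c_0$ is small.

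Under a small perturbation, the functions $y$, $\alpha$ and $\nu$ change uniformly little, and $r$ changes by a factor close to $1$. Since $\nu^\Gamma$ vanishes on $\partial M$ both before and after the perturbation, it changes by a small multiple of $r$. The same holds for $\ip{\nu}{\partial_z}=g_\Gamma(\nu^\Gamma,\partial_z)$. Thus all the conditions persist.
\end{proof}

\subsection{Finite-Time Singularities}

\begin{proposition}\label{prop:sing}
If $\eps$ is small enough, then the flow of every small perturbation of $(\iota_\eps,g_0)$ has maximal time $T\le2\eps<t_1$.
\end{proposition}

\begin{proof}
Assume that $2\eps<t_1$, and suppose that $T>2\eps$. Theorem \ref{thm:est} then applies on $[0,2\eps]$. Let $\phi(z_0)$ be the value of $\alpha$ at time $2\eps$ at the boundary point $y_0=(z_0,0)$. The function $\phi$ is continuous, and Theorem \ref{thm:est}(2) gives $\phi(6)\ge\frac{11}2$ and $\phi(-6)\le-\frac{11}2$. We will show that
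\begin{equation}\label{eq:omit}
\phi\ne\tfrac52\ \text{ on }[0,6],\qquad \phi\ne-\tfrac52\ \text{ on }[-6,0].
\end{equation}
The first statement implies $\phi(0)>\frac52$, and the second implies $\phi(0)<-\frac52$. This is the desired contradiction.

Fix $z_0\in[0,6]$ and set
\[
\Omega=\{(p,t):\ t\le2\eps,\ |\alpha-\tfrac52|\le\tfrac74,\ |y-y_0|\le1,\ r\le\tfrac14\}.
\]
The points of \eqref{eq:graph} with $|\alpha-\frac52|\le2$, $|s|\le3$ and $\eps\le r\le\frac12$ have height $z=-3$. Hence, in the larger region where $|\alpha-\frac52|\le\frac{15}8$, $|y-y_0|\le2$ and $r\le\frac13$, the perturbed initial hypersurface satisfies $r\le2\eps$. Given $\delta>0$, Lemma \ref{lem:speed}, applied with a small multiple of $\delta$, therefore shows that
\begin{equation}\label{eq:thin}
r<\delta\quad\text{on }\Omega,
\end{equation}
provided that $\eps$ is small in terms of $\delta$.

Consider
\[
\Psi=r^2+6\delta\,r\cos(\alpha-\tfrac52)-\eta\,|y-y_0|^2 .
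\]
The middle term is linear in $\xi$. By \eqref{eq:convex} and \eqref{eq:r2}, $\Box\Psi\le-1+C\delta+C\eta$ on $\Omega$ if $\delta\le r_0$. Fix $\eta>0$, and then $\delta<\min\{r_0,\frac1{13}\}$, so that
\[
\Box\Psi\le-\tfrac12\qquad\text{and}\qquad 7\delta^2<\eta .
\]
Then take $\eps<\delta/4$ so small that \eqref{eq:thin} holds. These choices are uniform in $z_0$.

We check the boundary values of $\Psi$ on $\Omega$. Since $6\cos\frac74<-1$, we have $\Psi\le0$ where $|\alpha-\frac52|=\frac74$. Also $\Psi\le0$ where $|y-y_0|=1$ or $r=0$, and the value $r=\frac14$ does not occur. At $t=0$ we have $\Psi\le4\eps^2+12\delta\eps\le\eps$. The maximum principle yields
\[
\Psi\le\eps-\tfrac t2\quad\text{on }\Omega .
\]
In particular, $\Psi\le0$ at $t=2\eps$.

Suppose that $\phi(z_0)=\frac52$. Move a small distance $h$ into the hypersurface from $y_0$ along the conormal, at time $2\eps$. The resulting point lies in $\Omega$, and $\Psi=6\delta h+o(h)>0$ there, which is impossible. This proves the first half of \eqref{eq:omit}. The second half follows in the same way from the step at height $3$.
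\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\eps$ as in Proposition \ref{prop:sing} and put $F_*=\Phi\circ\iota_\eps$. The modification takes place in $\{|y|\le15,\ r\le4\}$. In the original metric, this is an arbitrarily small neighborhood of the given boundary point. This proves the last sentence of the theorem.

Let $F_0$ be $C^\infty$-close to $F_*$. Choose a local diffeomorphism $\Phi':N\to\overline N$ close to $\Phi$ with the following properties: $\Phi'=F_0$ on $\Gamma$, and along $\Gamma$ the vectors $d\Phi'(\partial_{\xi_1})$ and $d\Phi'(\partial_{\xi_2})$ are orthonormal and normal to $F_0|_\Gamma$. Then $g=(\Phi')^*g_{\overline N}$ satisfies \eqref{eq:split}. Moreover $F_0=\Phi'\circ F_0'$, where $(F_0',g)$ is a small perturbation of $(\iota_\eps,g_0)$.

By Propositions \ref{prop:ass} and \ref{prop:sing}, the flow of $F_0'$ has maximal time $T<t_1$. By Theorem \ref{thm:est}, it stays in a compact subset of $N$, so $|A|$ blows up at time $T$, while $H$ is bounded on $[T/2,T)$. Its image under $\Phi'$ is the flow of $F_0$. This proves (1) and (2).

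For (3) we follow Cooper \cite{Coo11}. Blow up at points satisfying \eqref{eq:points}. Since $H$ is bounded, the limit is a minimal hypersurface $\Sigma$ in $\R^{n+1}$, possibly with boundary, with $|A|=1$ at its base point. Suppose that $\int_{T/2}^T\sup_M|A|\,dt<\infty$. The induced metrics have time derivative $-2HA$, so they converge uniformly to a continuous Riemannian metric on $M$. Then $\Sigma$ is intrinsically isometric to a Euclidean space or half-space. The Gauss equation gives $|A|^2=-\operatorname{Scal}_\Sigma=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Apply the construction to a totally geodesic hemisphere bounded by the fixed sphere of $R'$. Near that sphere, $R'$ acts by $\xi\mapsto-\xi$. For small $\rho$ we have $\iota_\eps(y,\rho)=(y,\rho e^{i\omega(y)})$. Hence $F_*$ extends by reflection to a smooth equivariant immersion of $S^n$.

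The flow of any nearby equivariant immersion remains equivariant. On the equator of $S^n$, its mean curvature vector is both fixed by $R'$ and normal to the fixed sphere, so it vanishes. The restriction of the flow to a hemisphere therefore solves \eqref{eq:flow} with initial data in $\mathcal U$, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{The Singularity Model for Surfaces}

We use two theorems of Osserman \cite[\S9]{Oss86}. A complete orientable minimal surface in $\R^3$ of finite total curvature is conformally a compact Riemann surface with finitely many punctures, and its Gauss map extends holomorphically across them. If the extended Gauss map has degree one, then the surface is a catenoid or Enneper's surface.

\begin{proof}[Proof of Theorem \ref{thm:enneper}]
We work with the lifted flow in $(N,g)$. Its area is non-increasing, $H$ is bounded, and the geodesic curvature of its boundary is bounded by the curvature of $\Gamma$. The Gauss equation and the Gauss--Bonnet theorem therefore bound $\int_M|A|^2$ uniformly on $[T/2,T)$.

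After passing to a subsequence, $F_{t_j}(p_j)$ converges to a point $x_\infty\in N$, and the blow-ups converge to a complete, connected, two-sided, non-flat minimal surface $\Sigma$ of finite total curvature. Since $\Gamma$ is embedded, the boundary of $\Sigma$ is either empty or a single straight line $\ell$.

In the first case let $\widehat\Sigma=\Sigma$. In the second, let $\widehat\Sigma$ be the double of $\Sigma$ obtained by Schwarz reflection in $\ell$. The Gauss image of the added half is then the mirror image of that of $\Sigma$ in the plane $\ell^\perp$. In both cases, the extended Gauss map of $\widehat\Sigma$ has some degree $k\ge1$, so it is onto.

By Theorem \ref{thm:est}(3),
\[
\ip{\nu}{X_0(x_\infty)}\ge c\,(r+\vartheta)^2(x_\infty)\quad\text{on }\Sigma .
\]
If the right side were positive, the Gauss image of $\Sigma$ would lie in a closed cap smaller than a hemisphere. Two such caps cannot cover the sphere. Hence $r=\vartheta=0$ at $x_\infty$, and $\ip{\nu}{\partial_z}\ge0$ on $\Sigma$. One hemisphere does not cover the sphere either. So $\Sigma$ has a boundary line $\ell$, which is parallel to $\partial_z$.

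The function $\ip{\nu}{\partial_z}$ is nonnegative and superharmonic on $\Sigma$. It vanishes on $\ell$, and it is not identically zero because the Gauss map is open. It is therefore positive in the interior and has nonzero normal derivative along $\ell$. Consequently, the preimage in $\widehat\Sigma$ of the equator $\{\ip{\nu}{\partial_z}=0\}$ is exactly $\ell$, and the Gauss map has no critical points on $\ell$. All but finitely many points of the equator have $k$ preimages. Thus $\nu$ turns monotonically along $\ell$ through a total angle $2\pi k$.

On the other hand, $\nu=-ie^{i\alpha}$ on $\partial M$. By Theorem \ref{thm:est}(2), the oscillation of $\alpha$ on boundary arcs shrinking to $x_\infty$ is at most $12+o(1)$. Hence $2\pi k\le12$, and $k=1$. The catenoid contains no straight line, so $\widehat\Sigma$ is Enneper's surface, and $\Sigma$ is one of its halves.
\end{proof}

\end{document}
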